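\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[centering,textwidth=6.5in,textheight=9in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
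\newcommand{\sfE}{\mathsf{E}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\sfW}{\mathsf{W}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\pH}{{}^p\!H}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Cohomology of Coulomb branches: weights, supports and Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the rational cohomology of the Braverman--Finkelberg--Nakajima Coulomb branch of an arbitrary connected reductive group with an arbitrary representation. Its intersection cohomology, and the cohomology of any projective symplectic resolution, are of Hodge--Tate type, and the weight filtration is the perverse filtration of the integrable system. We give a closed formula for the $\sfE$-polynomial of a resolution, as a finite sum over commuting pairs in the Weyl group. For conical Coulomb branches this determines all Betti numbers. When no resolution exists, the same formula computes a canonical stringy cohomology. For every quiver, its Euler characteristic is that of the corresponding Nakajima quiver variety.
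\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a connected complex reductive group of rank $n$, with maximal torus $T$ and Weyl group $W$, and let $N$ be a finite dimensional representation of $G$. The Coulomb branch $X=\cM(G,N)$ of Braverman--Finkelberg--Nakajima \cite{BFN} is an affine variety of dimension $2n$ with symplectic singularities \cite{Bellamy}. It comes with an integrable system $\pi:X\to\fc=\ft/W$ whose general fiber is the dual torus $T^\vee$. Examples include hypertoric varieties, slices in affine Grassmannians \cite{BFN2} and, for $N=0$, the universal centralizer of the dual group \cite{BFM}.

The topology of $X$ has mostly been studied through other models of the same variety. This is the case for tori \cite{HS,PW}, for quivers of finite type \cite{Lusztig,BFN2} and for quivers of affine type $A$ \cite{Nakajima}. For general $(G,N)$, the Hilbert series is given by the monopole formula \cite{CHZ,BFN}, and Webster \cite{Webster} has reduced the classification of symplectic leaves to that of zero-dimensional ones. Jin \cite{Jin} proved that the universal centralizer of an adjoint group is rationally acyclic. Guided by Hitchin systems, Jin also conjectured that every (resolved) Coulomb branch of a semisimple group has pure cohomology.

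The goal of this paper is to determine the weights, and to find a counterpart of Hausel's formula for the Betti numbers of quiver varieties \cite{Hausel}, with no hypothesis on $(G,N)$.

Since $X$ need not have a symplectic resolution, we use the following substitute, modeled on orbifold cohomology. Call a divisor $E$ over $X$ \emph{relevant} if its center is the closure of a symplectic leaf $S$ and its log discrepancy $a(E)$ equals $\frac12\codim S$. There are finitely many of these. Let $\widehat S_E$ be the normalization of $\overline S$ in the function field of $E$; it is finite over $\overline S$. Put
\begin{equation}\label{eq:Hst}
H^m_\st(X)=IH^m(X,\bQ)\oplus\bigoplus_{E\text{ relevant}}IH^{m-2a(E)}(\widehat S_E,\bQ)(-a(E)).
\end{equation}
For every projective symplectic resolution $\widetilde X\to X$ we have $H^*(\widetilde X,\bQ)\cong H^*_\st(X)$ (Lemma \ref{lem:stringy}). In particular $H^*_\st(X)=H^*(X,\bQ)$ if $X$ is smooth. Let $\sfW$ be the weight filtration, and let $\sfP$ be the perverse Leray filtration of $\pi$, normalized to start at $0$.

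\begin{thm}\label{thm:PW}
Let $H^*$ be $IH^*(X,\bQ)$ or $H^*_\st(X)$. Then $H^*$ is of Hodge--Tate type, and
\[
\sfW_{2k}H^*=\sfW_{2k+1}H^*=\sfP_kH^*\quad\text{for all }k.
\]
Moreover $\gr^\sfW_{2k}H^m=0$ unless $m/2\le k\le\min(m,n)$.
\end{thm}

Thus purity always holds in the middle degree $2n$, and it holds in all degrees exactly when $\gr^\sfP_kH^m=0$ for $m\ne2k$. It can fail for semisimple $G$ (Example \ref{ex:impure}). Theorem \ref{thm:PW} has the shape of the $P=W$ identity of \cite{dCHM}, but here both filtrations come from one algebraic structure.

Our main result needs some notation. Let $\Lambda=X^\bullet(T)$, and let $\Phi\subset\Lambda$ be the set of nonzero weights of $N\oplus\fg$. For $\chi\neq0$ put
\[
\nu_\chi=\dim N_\chi-\dim\fg_\chi\ \ge-1 .
\]
For commuting $w,v\in W$, let $\Lambda_{w,v}=(\Lambda/(1-w)\Lambda)^v$. To an orbit $O$ of $\langle w,v\rangle$ on $\Phi$ we attach:
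\begin{itemize}
\item the common value $\nu_O$ of $\nu_\chi$ on $O$, and the common size $e_O$ of the $w$-orbits in $O$;
\item the number $k_O$, equal to $e_O$ divided by the largest order of an eigenvalue of $w$ on the span of $O$;
\item the element $\beta_O\in\Lambda_{w,v}$, the sum of representatives of the $w$-orbits in $O$.
\end{itemize}
A set $I$ of orbits, possibly empty, is \emph{independent} if the $\beta_O$, $O\in I$, are linearly independent over $\bQ$. In that case let $m(I)$ be the order of the torsion subgroup of $\Lambda_{w,v}/\sum_{O\in I}\bZ\beta_O$. Let $F(w,I)$ be the subspace of $\ft^w$ on which all weights in $\bigcup_{O\in I}O$ vanish. Define
\begin{equation}\label{eq:Z}
Z_{G,N}(q)=\frac1{|W|}\sum_{wv=vw}\ \sum_{I\text{ independent}}m(I)\,\det\big(q-v\mid F(w,I)\big)\prod_{O\in I}\nu_Ok_O .
\end{equation}

\begin{thm}\label{thm:main}
For every $(G,N)$,
\[
\sum_{m,k}(-1)^m\dim\gr^\sfW_{2k}H^m_\st(X)\,q^{n-k}=Z_{G,N}(q).
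\]
In particular every projective symplectic resolution of $X$ has $\sfE$-polynomial $q^nZ_{G,N}(q)$. Suppose that the theory is good or ugly, that is, $\sum_\chi\nu_\chi|\langle\chi,\lambda\rangle|>0$ for all coweights $\lambda\ne0$. Then $H^*_\st(X)$ is pure, vanishes in odd degrees, and
\[
\sum_k\dim H^{2k}_\st(X)\,q^{n-k}=Z_{G,N}(q).
\]
\end{thm}

The answer is polynomial in the weight multiplicities of $N$. We also compute Batyrev's stringy $\sfE$-function of every Coulomb branch (Corollary \ref{cor:Est}).

For quivers, \eqref{eq:Z} can be summed. Fix a finite quiver and a framing vector $\mathbf r$. For a dimension vector $\mathbf d$, let $X_{\mathbf d,\mathbf r}$ and $Z_{\mathbf d,\mathbf r}$ be attached to
\[
G=\prod_iGL_{d_i},\qquad N=\bigoplus_{i\to j}\mathrm{Hom}(\bC^{d_i},\bC^{d_j})\oplus\bigoplus_i\mathrm{Hom}(\bC^{r_i},\bC^{d_i}).
\]
Let $\mathfrak M(\mathbf d,\mathbf r)$ be the smooth Nakajima quiver variety, and let $A_\alpha$ be the Kac polynomials.

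\begin{cor}\label{cor:quiver}
Writing $\mathrm{eu}$ for the Euler characteristic, we have
\[
\sum_{\mathbf d}Z_{\mathbf d,\mathbf r}(q)\,x^{\mathbf d}=\Big(\sum_{\mathbf d}\mathrm{eu}\big(\mathfrak M(\mathbf d,\mathbf r)\big)x^{\mathbf d}\Big)\prod_{\alpha>0}\Big(\frac{1-x^\alpha}{1-qx^\alpha}\Big)^{A_\alpha(1)} .
\]
Hence $H^*_\st(X_{\mathbf d,\mathbf r})$ and $H^*(\mathfrak M(\mathbf d,\mathbf r),\bQ)$ have the same Euler characteristic. For good or ugly theories they have the same total dimension.
\end{cor}

Symplectic duality predicts the last equality when both branches are resolved. The corollary requires no resolution of the Coulomb branch.

Both theorems rest on the filtration of $\bC[X]$ by a zonotope, whose associated graded algebra is very simple. In \S\ref{sec:support} we use it to compactify $X$ over $\fc$ and to prove a support theorem for the non-proper map $\pi$. This part follows Ng\^o \cite{Ngo}; see \cite{dCKS} for proper Lagrangian fibrations, and \cite{Balibanu} for a partial compactification of the universal centralizer. In \S\ref{sec:volume} we integrate $p$-adically along the fibers of $\pi$, as Groechenig--Wyss--Ziegler \cite{GWZ} did for Hitchin systems. The integral points of a fiber are hard to describe when some $\nu_\chi$ is negative. We therefore enlarge the domain by a truncation parameter and prove that its volume is a polynomial in this parameter, an idea borrowed from Arthur's trace formula \cite{Arthur}. Descriptions of $X$ in terms of abelian data appear in \cite{BF,Webster}, and Kac polynomials were related to the monopole formula in \cite{MW}.

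We point out two limits of these results. For $IH^*(X)$ we express the $\sfE$-polynomial through the irreducible components of the fibers of $\pi$, but we do not count those components. For bad theories, the $\sfE$-polynomial need not determine the Betti numbers.

\section{Preliminaries}

\subsection{Set-up}\label{subsec:setup}
All sheaves are mixed Hodge modules \cite{Saito}, all functors are derived, and $\IC$ denotes the perverse intersection complex. We write $y^\mu$, $\mu\in X_\bullet(T)$, for the characters of $T^\vee$, and $\pr:\ft\to\fc$ for the quotient map. For $x\in\bR$ put $x_\pm=\max(\pm x,0)$.

A \emph{flat} is an intersection $F\subset\ft$ of hyperplanes $\ker\chi$ with $\chi\in\Phi$. For example, $\ft$, $\ft^w$ and $F(w,I)$ are flats. Let $\ft_F\subset\ft$ be the complement of those hyperplanes that do not contain $F$, and put $F^\circ=F\cap\ft_F$. Let $W_F\subset\widetilde W_F$ be the pointwise and setwise stabilizers of $F$. The group $\widetilde W_F/W_F$ acts freely on $F^\circ$, and the quotients stratify $\fc$.

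Fix a finite $W$-stable set $\Psi=-\Psi\subset\Lambda\setminus\{0\}$ that contains $\Phi$ and spans $\Lambda_\bQ$. Let $\Sigma$ be the fan in $\ft_\bR$ cut out by $\Psi$, and let $\Sigma^+$ be the set of its dominant cones. Put
\[
h(\mu)=\sum_{\chi\in\Psi}\langle\chi,\mu\rangle_+=\sum_{\chi\in\Psi}\langle\chi,\mu\rangle_- .
\]
This function is $W$-invariant and positive away from $0$. We have $h(\lambda+\mu)\le h(\lambda)+h(\mu)$, with equality exactly when $\lambda$ and $\mu$ lie in a common cone. For $\sigma\in\Sigma$, let $\eta_\sigma\in\Lambda$ be the sum of those $\chi\in\Psi$ that are positive on the relative interior $\sigma^\circ$.

\begin{lemma}\label{lem:h}
\begin{itemize}
\item[(i)] If $\mu\in\conv(W\lambda)\setminus W\lambda$, then $h(\mu)<h(\lambda)$.
\item[(ii)] We have $\eta_\sigma\le h$, with equality exactly on $\sigma$. If $\sigma\in\Sigma^+$, then $\eta_\sigma$ is dominant and has the same stabilizer in $W$ as any $\lambda\in\sigma^\circ$.
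\end{itemize}
\end{lemma}

\begin{proof}
Each cone lies in a closed Weyl chamber, so it contains at most one point of $W\lambda$. This gives (i). The first part of (ii) is checked on each pair $\pm\chi$. For a simple root $\alpha$ it gives $\langle\eta_\sigma,s_\alpha\lambda\rangle\le\langle\eta_\sigma,\lambda\rangle$, with equality only if $s_\alpha\lambda=\lambda$. So $\langle\eta_\sigma,\alpha^\vee\rangle>0$ if $\langle\alpha,\lambda\rangle>0$. If $\langle\alpha,\lambda\rangle=0$, then $s_\alpha$ fixes $\sigma$, hence $\eta_\sigma$.
\end{proof}

\subsection{Review of the geometry of Coulomb branches}
The algebra $\cA=\bC[X]$ is a finitely generated normal Poisson domain, defined over $\bQ$, and the smooth locus of $X$ carries a symplectic form $\omega$ \cite[\S6]{BFN}. We use the following facts.

\subsubsection{Monopole operators}\label{subsubsec:monopole}
(See \cite[\S\S5--6]{BFN}.) There is an identification $\pi^{-1}(\ft^\circ/W)=(\ft^\circ\times T^\vee)/W$. Up to an overall sign, it carries the bracket to the standard one, $\{\chi,y^\mu\}=\langle\chi,\mu\rangle y^\mu$. Put
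\[
r^\mu=y^\mu\prod_{\chi\in\Phi}\chi^{\nu_\chi\langle\chi,\mu\rangle_-}.
\]
For dominant $\lambda$ and $f\in\bC[\ft]^{W_\lambda}$ there are elements of $\cA$, linear in $f$, of the form
\begin{equation}\label{eq:M}
M_\lambda(f)=\sum_{w\in W/W_\lambda}w(f)\,r^{w\lambda}+\sum_{\mu\in\conv(W\lambda)\setminus W\lambda}c_\mu r^\mu,\qquad c_\mu\in\bC[\ft^\circ],
\end{equation}
and $\cA=\bigoplus_\lambda M_\lambda(\bC[\ft]^{W_\lambda})$. The algebra $\cA$ has a grading for which $M_\lambda(f)$ can be chosen homogeneous of degree $2\deg f+\sum_\chi\nu_\chi|\langle\chi,\lambda\rangle|$. For good or ugly theories, the resulting $\bC^\times$-action contracts $X$ to a point.

\subsubsection{Local structure along a flat}\label{subsubsec:local}
Let $F$ be a flat, $T_F\subset T$ the subtorus with Lie algebra $F$, and $L$ its centralizer. The localization theorem gives an isomorphism
\[
X_F:=X\times_\fc(\ft_F/W_F)\cong\cM(L,N^{T_F})\times_{\ft/W_F}(\ft_F/W_F),
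\]
which is the identity on $(\ft^\circ\times T^\vee)/W_F$ (see \cite[\S5]{BFN} and \cite{Webster}).

Fix a $W$-invariant rational inner product. Let $L'\subset L$ be the connected normal subgroup with Cartan subalgebra $F^\perp$, and let $B=(L/L')^\vee\subset T^\vee$. The map $L\to L/T_F\times L/L'$ is an isogeny, so \cite[\S3(vii)]{BFN} gives
\begin{equation}\label{eq:product}
\cM(L,N^{T_F})=\big(\cM(L/T_F,N^{T_F})\times F\times B\big)/\Gamma .
\end{equation}
Here the finite group $\Gamma=(T/T_F)^\vee\cap B$ acts trivially on the base $\ft/W_F=(F^\perp/W_F)\times F$, and freely on $B$ by translations. In particular $B$ acts on $X_F$. The action of $\widetilde W_F/W_F$ on $X_F$ normalizes this action, as one sees over $\ft^\circ$.

\subsection{Stringy cohomology}\label{subsec:stringy}
In this subsection $X$ is any variety of dimension $2n$ with symplectic singularities. It has finitely many leaves, which are the strata of the iterated singular loci \cite[Theorem 2.3]{Kaledin}. Put $c_S=\frac12\codim S$. Let $\cS_X$ be the direct sum of $\IC_X$ and of the direct images of $\IC_{\widehat S_E}(-a(E))$ for relevant $E$. It is pure of weight $2n$, and $H^m_\st(X)=H^{m-2n}(X,\cS_X)$.

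Let $f:X'\to X$ be a functorial log resolution on which the preimage of each iterated singular locus is a divisor \cite{Kollar}. Let $D_j$ be its exceptional components. Let $D_J^\circ$ be the set of points that lie on $D_j$ exactly for $j\in J$. Local Hamiltonian flows lift to $X'$. Hence each $D_j$ maps onto a leaf closure, and each component of $D_J^\circ$ maps submersively to a leaf $S$, with fibers of dimension $2c_S-|J|$. If $J\neq\emptyset$, then some $D_j$ with $j\in J$ has center $\overline S$.

\begin{lemma}\label{lem:stringy}
\begin{itemize}
\item[(i)] A divisor $E$ with center $\overline S$ has $a(E)\ge c_S$. The relevant divisors are among the $D_j$, and the part $S_E$ of $\widehat S_E$ over $S$ is \'etale over $S$.
\item[(ii)] Up to shift, the formation of $\cS_X$ commutes with \'etale pullback and with taking the product with a smooth symplectic variety.
\item[(iii)] If $\varrho:\widetilde X\to X$ is a projective symplectic resolution, then $\varrho_*\bQ[2n]\cong\cS_X$.
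\end{itemize}
\end{lemma}

\begin{proof}
Let $D_j$ have center $\overline S$. By \cite[Lemma 2.9]{Kaledin}, the restriction of $f^*\omega$ to $D_j$ is generically pulled back from $S$. So $f^*\omega$ has corank at least $2c_S-2$ along $D_j$, and its Pfaffian vanishes to order at least $c_S-1$. Thus $a(D_j)\ge c_S$. Any other divisor with center $\overline S$ has its center on $X'$ strictly inside such a $D_j$, so its log discrepancy exceeds $a(D_j)$. The map $D_j\cap f^{-1}(S)\to S$ is smooth and proper, so its Stein factorization is \'etale over $S$. This proves (i), and (ii) follows from the functoriality of $f$.

The map $\varrho$ is semismall \cite[Lemma 2.11]{Kaledin}, and Hamiltonian flows trivialize it along leaves. So $\varrho_*\bQ[2n]$ is the sum of the $\IC(S,\mathcal L_S)(-c_S)$, where $\mathcal L_S$ is spanned by the $c_S$-dimensional components of the fibers \cite{dCM}. Let $E$ have center $\overline S$ on $X$ and center $Y$ on $\widetilde X$. Then $a(E)\ge\codim Y\ge c_S$. The first inequality is an equality only for the divisor obtained by blowing up the generic point of $Y$, and its function field is purely transcendental over $\bC(Y)$. So the relevant divisors correspond to the components $Y$ of $\varrho^{-1}(S)$ of codimension $c_S$, with the same Stein factorizations. This proves (iii).
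\end{proof}

\section{Proof of the support theorem}\label{sec:support}

In this section $X=\cM(G,N)$, and $\cK$ is either $\IC_X$ or $\cS_X$.

\subsection{A compactification over $\fc$}\label{subsec:cpt}
Let $\cA_{\le j}\subset\cA$ consist of the elements that involve only $y^\mu$ with $h(\mu)\le j$. Products and brackets map $\cA_{\le i}\times\cA_{\le j}$ to $\cA_{\le i+j}$, and $\cA_{\le0}=\bC[\fc]$. Let $\bC[\Sigma]$ be the ring with basis $r^\mu$ in which $r^\lambda r^\mu=r^{\lambda+\mu}$ if $\lambda,\mu$ lie in a common cone, and $r^\lambda r^\mu=0$ otherwise. By \eqref{eq:M} and Lemma \ref{lem:h},
\begin{equation}\label{eq:gr}
\gr\cA=(\bC[\ft]\otimes\bC[\Sigma])^W,\qquad\{\chi,r^\mu\}=\langle\chi,\mu\rangle r^\mu,\qquad\{r^\lambda,r^\mu\}=0 .
\end{equation}
The last equality holds because $\langle\chi,\lambda\rangle_-\langle\chi,\mu\rangle$ is symmetric in $\lambda,\mu$ when they lie in a common cone.

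The algebra \eqref{eq:gr} is finitely generated. So for suitable $\ell$, the Poisson algebra $\widehat\cA=\bigoplus_j\cA_{\le j\ell}\,t^j$ is finitely generated in degree one over $\bC[\fc]$. Put $\overline X=\Proj\widehat\cA$. The map $\overline\pi:\overline X\to\fc$ is projective, and $X$ is the complement of the ample Cartier divisor $\partial X=\{t=0\}$. The reduced cone over $\partial X$ is $\Spec\bigoplus_j\gr_{j\ell}\cA$. Call a closed subset of $\overline X$ \emph{Hamiltonian} if its cone is a Poisson subvariety of $\Spec\widehat\cA$.

\begin{lemma}\label{lem:dim}
Let $b\in\fc$.
\begin{itemize}
\item[(i)] If $Y\subset\partial X$ is Hamiltonian, then every component of $Y\cap\overline\pi^{-1}(b)$ has dimension at most $\frac12(\dim Y-1)$.
\item[(ii)] If $S\subset X$ is a leaf, then $\dim S\cap\pi^{-1}(b)\le\frac12\dim S$.
\end{itemize}
\end{lemma}

\begin{proof}
The scheme $\Spec\bC[\Sigma]$ is a union of tori indexed by the cones. On the torus indexed by $\sigma$, which has dimension $\dim\sigma$, the function $r^\mu$ is nonzero exactly for $\mu\in\sigma$. So the cone over $\partial X$ has strata indexed by $\sigma\in\Sigma^+$, whose fibers over $\fc$ have dimension $d=\dim\sigma$.

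Choose linearly independent $\lambda_1,\dots,\lambda_d\in\sigma^\circ\cap\ell X_\bullet(T)$. Choose linear forms $\theta_1,\dots,\theta_d$ dual to them and fixed by their common stabilizer. On the stratum $\sigma$, the symbols of $M_{\lambda_i}(1)$ and $M_{\lambda_j}(\theta_j)$ have the brackets
\[
\{r^{\lambda_i},r^{\lambda_j}\}=0,\qquad\{\theta_jr^{\lambda_j},r^{\lambda_i}\}=\delta_{ij}r^{\lambda_i+\lambda_j}.
\]
So the bracket has rank at least $2d$ there, and a Poisson subvariety meeting the stratum has dimension at least $2d$. Applying this to the cone over $Y$ gives (i).

The closure of an $e$-dimensional component of $S\cap\pi^{-1}(b)$, with $e>0$, meets $\partial X$ in dimension $e-1$. This intersection lies in the Hamiltonian set $\overline S\cap\partial X$, which has dimension $\dim S-1$. Now (ii) follows from (i).
\end{proof}

Let $\Irr(b)$ be the set of $n$-dimensional components of $X^{\mathrm{reg}}\cap\pi^{-1}(b)$. If $\cK=\cS_X$, we add to it the $(n-a(E))$-dimensional components of $S_E\times_X\pi^{-1}(b)$, for all relevant $E$.

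\begin{lemma}\label{lem:top}
We have $H^k_c(\pi^{-1}(b),\cK)=0$ for $k>0$, and $H^0_c(\pi^{-1}(b),\cK)=\bQ[\Irr(b)](-n)$.
\end{lemma}

\begin{proof}
Consider a summand $\IC(S,\mathcal L)(-c_S)$ of $\cK$. By the Hamiltonian flows, its stalks are constant along leaves. On a leaf $S'\ne S$ they lie in degrees $<-\dim S'$. By Lemma \ref{lem:dim}(ii), its compactly supported cohomology on $\pi^{-1}(b)\setminus S$ vanishes in degrees $\ge0$. In degree $-1$ it has weights at most $2n-1$. On $\pi^{-1}(b)\cap S$ the cohomology vanishes in degrees $>0$, and in degree $0$ it is a sum of copies of $\bQ(-n)$ indexed by the stated components. The connecting map vanishes for weight reasons.
\end{proof}

The next proposition replaces the properness of the Hitchin map.

\begin{prop}\label{prop:punctual}
A composition factor of $\pH^j(\pi_!\cK)$ supported at a point occurs only for $j=0$, and it is isomorphic to $\bQ(-n)$.
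\end{prop}

\begin{proof}
The inclusion $\jmath:X\to\overline X$ is affine, so $\jmath_!\cK$ is perverse. Each of its composition factors $P$ is either a summand of $\jmath_{!*}\cK$ or supported on $\partial X$. It suffices to prove the statement for each $\overline\pi_*P$.

Pull back to the punctured cone over $\overline X$, which is a $\bC^\times$-torsor. Near a point where a Hamiltonian vector field is nonzero, this cone is analytically the product of a disc and a transversal, with the field along the disc. The flow preserves $\{t=0\}$ and the cone over each leaf. So $\jmath_!\cK$ is pulled back from the transversal, and so is each of its perverse subquotients \cite[\S4.2.6]{BBD}. Therefore the closure of the support of $\cH^{-i}(P)|_{\partial X}$ is Hamiltonian. It has dimension at most $i$. By Lemma \ref{lem:dim}(i),
\[
H^k(\partial X\cap\overline\pi^{-1}(b),P)=0\quad\text{for }k\ge0 .
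\]
Together with Lemma \ref{lem:top}, this shows that $H^k(\overline\pi^{-1}(b),P)$ vanishes for $k>0$ and is a sum of copies of $\bQ(-n)$ for $k=0$.

Since $P$ is pure, the decomposition theorem shows that the part of $\pH^j(\overline\pi_*P)$ supported at $b$ is a summand of $H^j(\overline\pi^{-1}(b),P)$. This settles $j\ge0$. The case $j<0$ follows by relative hard Lefschetz.
\end{proof}

\subsection{Supports and weights}

\begin{thm}\label{thm:support}
There are finite dimensional $\bQ$-vector spaces $C_F$, indexed by the flats, with the following properties. The group $W$ acts on $\bigoplus_FC_F$ compatibly with its action on flats, and $W_F$ acts trivially on $C_F$. For each $j$, the semisimplification of $\pH^j(\pi_!\cK)$ is
\[
\Big(\pr_*\bigoplus_F\bQ_F[d_F]\otimes\textstyle\bigwedge^{d_F-j}F_\bQ\otimes C_F\,(d_F-j-n)\Big)^W,\qquad d_F=\dim F .
\]
\end{thm}

\begin{proof}
Fix a flat $F$ of dimension $d$, and work on the \'etale chart $\ft_F/W_F$ of $\fc$. Let $\pi'$ and $\cK'$ be the analogues of $\pi$ and $\cK$ for the pair $(L/T_F,N^{T_F})$, which has rank $n-d$. The group $\Gamma$ acts trivially on $H_c^*(B)$. So \eqref{eq:product} and Lemma \ref{lem:stringy}(ii) give
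\begin{equation}\label{eq:kunneth}
\pH^j(\pi_!\cK)=\bigoplus_i\pH^{j-i}(\pi'_!\cK')^\Gamma\boxtimes\bQ_F[d]\otimes H_c^{d+i}(B)
\end{equation}
on this chart. A composition factor supported inside $F^\circ$ therefore has support $F^\circ$, and comes from a factor of $\pi'_!\cK'$ supported at the origin.

Let $\cG^j$ be the summand of $\gr^\sfW\pH^j(\pi_!\cK)$ with strict support $F^\circ$. By Proposition \ref{prop:punctual}, only $i=j$ contributes to it. Hence there is a vector space $C_F$ such that
\[
\cG^j\cong\bQ_{F^\circ}[d]\otimes H_c^{d+j}(B)\otimes C_F(d-n).
\]

It remains to identify the action of $\widetilde W_F/W_F$. The sheaf $\cG^d$ is constant and equivariant, and this defines an action on $C_F$. As in \cite[\S7.4]{Ngo}, the trace map of the action $B\times X_F\to X_F$ gives maps
\[
H_{d-j}(B)\otimes\cG^d\longrightarrow\cG^j .
\]
They are equivariant by \S\ref{subsubsec:local}, and they are isomorphisms by \eqref{eq:kunneth}. Also $H_i(B)=\bigwedge^iF_\bQ(i)$ equivariantly. This determines all composition factors whose support has its generic point in $\pr(F^\circ)$. Since $F$ is smooth and $F\to\fc$ is finite, their intermediate extensions are the ones displayed.
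\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PW}]
By definition, $\sfP_kH^m$ is the image of $H^{m-2n}(\fc,{}^p\tau_{\le k-n}\pi_*\cK)$. The Verdier dual of $\cK$ is $\cK(2n)$. So by Theorem \ref{thm:support}, the semisimplification of $\pH^{k-n}(\pi_*\cK)$ is
\begin{equation}\label{eq:dual}
\Big(\pr_*\bigoplus_F\bQ_F[d_F]\otimes\textstyle\bigwedge^{k-\codim F}F_\bQ\otimes C_F\Big)^W(-k).
\end{equation}
Flats are contractible. Hence all cohomology groups of $\pH^{k-n}(\pi_*\cK)$ are sums of copies of $\bQ(-k)$. It follows that $\gr^\sfP_kH^*$ is a sum of copies of $\bQ(-k)$, which proves the first two assertions. A flat of codimension $c$ contributes to $\gr_k^\sfP H^m$ only if $m=k+c$ and $0\le c\le k\le n$. This gives the bounds.
\end{proof}

Taking Euler characteristics in \eqref{eq:dual}, we get
\begin{equation}\label{eq:E}
\sum_{m,k}(-1)^m\dim\gr^\sfW_{2k}H^m\,q^{n-k}=\frac1{|W|}\sum_{v\in W}\ \sum_{F=vF}\det(q-v\mid F)\operatorname{tr}(v\mid C_F).
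\end{equation}
By \eqref{eq:product}, the family of fibers of $\pi$ is constant over $F^\circ$. So $\Irr(F):=\Irr(\pr(a))$ does not depend on $a\in F^\circ$, and $\widetilde W_F/W_F$ acts on it by monodromy. These sets determine the $C_F$ recursively:

\begin{cor}\label{cor:irr}
As representations of $\widetilde W_F/W_F$, we have $\bQ[\Irr(F)]\cong\big(\bigoplus_{F'\supset F}C_{F'}\big)^{W_F}$.
\end{cor}

\begin{proof}
Restrict the composition factors of Theorem \ref{thm:support} to $\pr(F^\circ)$. Their total contribution to $\cH^{-i}(\pi_!\cK)$ is $\big(\bigoplus_{F'\supset F}\bigwedge^iF'_\bQ\otimes C_{F'}\big)^{W_F}(i-n)$. Different degrees carry different weights, so nothing cancels. Take $i=0$ and apply Lemma \ref{lem:top}.
\end{proof}

\section{Proof of the volume formula}\label{sec:volume}

\subsection{Integral models and the statement}
Let $R$ be the ring of integers of a number field, with finitely many primes inverted. We assume that $R$ is \'etale over $\bZ$ and contains the roots of unity of order $e=|W|$. We will enlarge $R$ finitely many times. In particular its residue characteristics exceed any given constant depending on $(G,N)$ and $\Psi$.

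Choose finitely many elements $M_\lambda(f)$ whose symbols generate $(R[\ft]\otimes R[\Sigma])^W$, and call them the \emph{generators}. We include $M_\lambda(1)$ for the primitive vector $\lambda$ of each ray of $\Sigma^+$. The relations among the symbols are finitely generated. After enlarging $R$, these relations lift over $R$, the brackets of generators are polynomials over $R$ in the generators, and the coefficients $c_\mu$ of the generators lie in $R[\ft^\circ]$. They then generate a Poisson $R$-form $\cA_R$ of $\cA$ with $\gr\cA_R=(R[\ft]\otimes R[\Sigma])^W$.

For $f\in R[\ft]^{W_\lambda}$ we may now take $M_\lambda(f)$ to be an $R$-linear combination of monomials in generators whose coweights lie in a common cone and add up to $\lambda$. Then \eqref{eq:M} and the direct sum decomposition after it hold over $R$. We also spread out the resolution of \S\ref{subsec:stringy}, with good reduction.

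Given a homomorphism $R\to\bF_q$, let $\cO$ be the ring of Witt vectors of $\bF_q$, let $K$ be its fraction field, and normalize $\val(p)=1$. The form $\omega^n$ defines a measure on $X(K)$, carried by the smooth locus. For $\bar b\in\fc(\bF_q)$ put
\[
\St(\bar b)=q^{2n}\vol\{x\in X(\cO):\pi(x)\equiv\bar b\}.
\]
The change of variables formula on $X'$ gives, as in \cite{Denef},
\begin{equation}\label{eq:denef}
\St(\bar b)=\sum_J\big|\big(D_J^\circ\cap(\pi f)^{-1}(\bar b)\big)(\bF_q)\big|\prod_{j\in J}\frac{q-1}{q^{a(D_j)}-1}.
\end{equation}

Let $K_e$ be the maximal abelian extension of $K$ of exponent $e$. It is obtained by adjoining $\varpi=p^{1/e}$ to the unramified extension of degree $e$. Its Galois group is $(\bZ/e)^2$, generated by an inertia element $\gamma$ and a Frobenius $\Fr$ fixing $\varpi$. For commuting $w,v$, let
\[
\ft_{w,v}=\{a\in\ft(\cO_{K_e}):\gamma(a)=wa,\ \Fr(a)=va\},
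\]
with Haar measure $da$ of total mass $1$. Let $\ft_{w,v}(\bar b)$ be the part lying over $\bar b$. Write $\ft(r)=\ker(w-\exp(2\pi\sqrt{-1}\,r))$ for $r\in\bQ$. For a suitable choice of $\gamma$, the elements of $\ft_{w,v}$ are the sums
\begin{equation}\label{eq:expand}
a=\sum_{i=0}^{e-1}a^{(i)}\varpi^i,
\end{equation}
where $a^{(i)}$ runs over the unramified twist by $v$ of the lattice $\ft(i/e)_\cO$. The number $\val\chi(a)$ is the same for all $\chi$ in an orbit $O$, and we call it $\val_O(a)$. It lies in $\frac1{e_O}\bZ$.

\begin{thm}\label{thm:volume}
For every $\bar b\in\fc(\bF_q)$,
\[
\St(\bar b)=\frac{q^n}{|W|}\sum_{wv=vw}\det(q-v\mid\ft^w)\sum_{I\text{ independent}}m(I)\int_{\ft_{w,v}(\bar b)}\prod_{O\in I}\nu_Oe_O\val_O(a)\,da .
\]
\end{thm}

\subsection{Truncation}
Let $\Omega=\{x\in X(K):\pi(x)\in\fc(\cO)\}$. For dominant $\lambda$, let $\cA[\lambda]\subset\cA_\cO$ consist of the elements that involve only $y^\mu$ with $\mu\in\conv(W\lambda)$. It is spanned by the $M_\mu(f)$ with such $\mu$. Consider functions $g=\xi+uh$ on dominant coweights, with $\xi\in\Lambda_\bR$ dominant and $u\ge0$. Put
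\[
\Omega(g)=\{x\in X(K):\val M(x)\ge-g(\lambda)\text{ for all dominant }\lambda\text{ and all }M\in\cA[\lambda]\}.
\]
The function $g$ is linear on cones, and $g(\mu)\le g(\lambda)$ for dominant $\mu\in\conv(W\lambda)$. So it suffices to impose these inequalities on the generators. We have $\Omega(0)=X(\cO)$ and $\Omega=\bigcup_u\Omega(uh)$.

A point $x\in\Omega$ over $\ft^\circ/W$ is represented by some $(a,y)\in(\ft^\circ\times T^\vee)(\overline K)$ with $a$ integral. Then $\val y\in\Lambda_\bQ$. Put $\dep(a)=\max(\{0\}\cup\{\val\chi(a):\chi\in\Phi\})$. For $\chi\in\Psi\setminus\Phi$ we read $\nu_\chi\val\chi(a)$ as $0$.

\begin{lemma}\label{lem:deep}
There is a constant $C\geq1$ such that, for $u>C\dep(a)$,
\[
x\in\Omega(uh)\iff\val y\in\sum_{\chi\in\Psi}\big(u+\nu_\chi\val\chi(a)\big)\,[0,\chi].
\]
\end{lemma}

\begin{proof}
Choose $C\ge1$ so that $\val c_\mu(a)\ge-C\dep(a)$ for all the coefficients $c_\mu$ of the generators. The condition on the right says that the function
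\[
\varphi_u(\mu)=\val r^\mu(a,y)+uh(\mu)=\langle\val y,\mu\rangle+\sum_{\chi\in\Psi}\big(u+\nu_\chi\val\chi(a)\big)\langle\chi,\mu\rangle_-
\]
is nonnegative. Suppose that it is. In a generator $M_\lambda(f)$, the terms indexed by $W\lambda$ have valuation at least $-uh(\lambda)$. By Lemma \ref{lem:h}(i), the other terms have valuation at least $-C\dep(a)-u(h(\lambda)-1)>-uh(\lambda)$. So $x\in\Omega(uh)$.

Otherwise, let $u'>u$ be minimal with $\varphi_{u'}\ge0$. All coefficients $u'+\nu_\chi\val\chi(a)$ are positive. So the zero set of $\varphi_{u'}$ is a single cone of $\Sigma$, which is nonzero by minimality. Let $\mu$ be the primitive vector of one of its rays, and $\lambda$ its dominant conjugate. No other conjugate of $\mu$ lies in this cone. Hence exactly one term of the generator $M_\lambda(1)$ has valuation $-u'h(\lambda)$, and all other terms have larger valuation. So $x\notin\Omega(uh)$.
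\end{proof}

Since $\Omega(uh)$ increases with $u$, the lemma shows that $\val y=O(1+u+\dep(a))$ on all of $\Omega(uh)$. The function $\dep$ has finite moments. So each $\Omega(uh)$ has finite volume.

\subsection{Polynomiality}
Fix $\bar b$, and let $V(k)$ be the volume of the part of $\Omega(kh)$ lying over $\bar b$.

\begin{prop}\label{prop:poly}
The function $V(k)$ is given by one polynomial for all integers $k\ge0$.
\end{prop}

The point is that $k=0$ is included. We prove this by cutting $\Omega\setminus\Omega(0)$ into pieces that are permuted by Hamiltonian flows. For $x\in\Omega(g)$, call $\lambda$ \emph{tight} if $\val M(x)=-g(\lambda)$ for some $M\in\cA[\lambda]$.

\begin{lemma}\label{lem:tight}
Let $g=\xi+uh$ with $\xi,u$ rational and $u>0$, and let $x\in\Omega(g)$. The tight coweights are the lattice points of one cone of $\Sigma^+$. Each of them satisfies $\val M_\lambda(1)(x)=-g(\lambda)$.
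\end{lemma}

\begin{proof}
The elements $p^{g(\lambda)}M_\lambda(f)$ span a ring over $\cO_{\overline K}$. Since $u>0$, its reduction is $(\overline\bF_q[\ft]\otimes\overline\bF_q[\Sigma])^W$. The point $x$ reduces to a point of the spectrum of this ring. Lift it to a point of $\ft\times\Spec\overline\bF_q[\Sigma]$ in the stratum of a dominant cone $\sigma$. There $\sum_{W/W_\lambda}w(f)r^{w\lambda}$ vanishes if $\lambda\notin\sigma$. If $\lambda\in\sigma$, it equals $fr^\lambda$, and $r^\lambda\ne0$.
\end{proof}

Let $\underline\sigma=(0\ne\sigma_1\subsetneq\dots\subsetneq\sigma_l)$ be a chain in $\Sigma^+$ with $l\geq1$, and let $\mathbf s\in\bQ_{>0}^l$. Put $|\mathbf s|=\sum_is_i$ and $\xi=\sum_is_i\eta_{\sigma_i}$, and define
\[
U(\underline\sigma,\mathbf s)=\{x\in\Omega(\xi):\val M_\lambda(1)(x)=-\langle\xi,\lambda\rangle\text{ for all coweights }\lambda\in\sigma_l\}.
\]

\begin{lemma}\label{lem:partition}
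The sets $U(\underline\sigma,\mathbf s)$ partition $\Omega\setminus\Omega(0)$. The set $U(\underline\sigma,\mathbf s)$ lies in $\Omega(uh)$ if $|\mathbf s|\le u$, and is disjoint from it otherwise. It is empty unless $\delta\mathbf s\in\bZ^l$, for a positive integer $\delta$ independent of $K$.
\end{lemma}

\begin{proof}
Given $x\in\Omega\setminus\Omega(0)$, let $u_1>0$ be minimal with $x\in\Omega(u_1h)$, and put $g_1=u_1h$. Suppose that $g_i=\xi_i+u_ih$ is defined, with $u_i>0$ and $x\in\Omega(g_i)$. Let $\sigma_i$ be its tight cone. Let $s_i\le u_i$ be maximal such that $x\in\Omega(g_{i+1})$, where
\[
g_{i+1}=g_i+s_i(\eta_{\sigma_i}-h),\qquad u_{i+1}=u_i-s_i .
\]
By Lemma \ref{lem:h}(ii), this step changes only the inequalities for generators outside $\sigma_i$, and those were strict. So $s_i>0$. If $u_{i+1}>0$, a new generator has become tight, so $\sigma_{i+1}\supsetneq\sigma_i$. After $l\le n$ steps we reach $u_{l+1}=0$, and then $x\in U(\underline\sigma,\mathbf s)$. Each step solves a linear equation whose leading coefficient lies in a fixed finite set of integers, and valuations of generators at $x$ are integers. This bounds the denominators.

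Conversely, let $x\in U(\underline\sigma,\mathbf s)$, and put
\[
g_i=\xi+\sum_{j\ge i}s_j(h-\eta_{\sigma_j}).
\]
For $i\le l$ we have $g_i\ge\xi$, with equality exactly on $\sigma_i$. So $x\in\Omega(g_i)$, with tight cone $\sigma_i$. Since $\sigma_1\neq0$ and $g_1=|\mathbf s|h$, the minimal $u_1$ is $|\mathbf s|$. Since $\sigma_{i+1}\supsetneq\sigma_i$, each $s_i$ is maximal. So the procedure applied to $x$ returns $(\underline\sigma,\mathbf s)$.
\end{proof}

\begin{lemma}\label{lem:flow}
Assume $\delta\mathbf s\in\bZ^l$ and $p>\delta+1$. Let $\mathbf s'$ be obtained from $\mathbf s$ by adding $1$ to $s_i$. There is a measure preserving bijection $U(\underline\sigma,\mathbf s)\to U(\underline\sigma,\mathbf s')$ that preserves $\pi(x)$ modulo $p$.
\end{lemma}

\begin{proof}
Put $\eta=\eta_{\sigma_i}$ and $\xi'=\xi-s_i\eta$; both are dominant. Let $K'=K(p^{1/\delta})$, with ring of integers $\cO'$. The elements
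\[
\widetilde M_\lambda(f)=p^{\langle\xi',\lambda\rangle}\,t^{\langle\eta,\lambda\rangle}M_\lambda(f)\in\cA_{K'}[t^{\pm1}]
\]
span a finitely generated Poisson algebra $\cB_0$ over $\cO'[t]$. Choose a coweight $\kappa\in\sigma_i^\circ$. Since $W_\kappa=W_\eta$, we can define
\[
\cB=\cB_0[\widetilde M_\kappa(1)^{-1}],\qquad\phi=M_\kappa(\eta)/M_\kappa(1)\in\cB,\qquad\nabla=t^{-1}\big(t\partial_t-\{\phi,\cdot\}\big).
\]

We claim that $\nabla$ preserves $\cB$. In the variables $z^\mu=t^{\langle\eta,\mu\rangle}y^\mu$, the elements of $\cB_0$ are polynomial in $t$. Setting $t=0$ gives a Poisson homomorphism $\epsilon:\cB_0\to K'[\ft^\circ\times T^\vee]$. Its kernel is $t\cB_0$, because \eqref{eq:M} is triangular. The maximum of $\eta$ on $\conv(W\kappa)$ is attained only at $\kappa$. So $\epsilon(\widetilde M_\kappa(f))$ is $f$ times a unit independent of $f$. Thus $\epsilon$ extends to $\cB$, with kernel $t\cB$, and $\epsilon(\phi)=\eta$. Finally $\epsilon(t\partial_t\psi)=\{\eta,\epsilon(\psi)\}$ for $\psi\in\cB$. So $t\partial_t\psi-\{\phi,\psi\}\in t\cB$, as claimed.

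The operator $\nabla$ is a derivation of both the product and the bracket, and $\nabla t=1$. Put $t_0=p^{s_i}$ and $t_1=pt_0$. Since $\val(t_1-t_0)\geq1/\delta>1/(p-1)$, the series $\exp((t_1-t_0)\nabla)$ converges on the $p$-adic completion of $\cB$. It is a Poisson automorphism, congruent to the identity modulo the maximal ideal of $\cO'$. It identifies the rigid fibers over $t_0$ and $t_1$, which are affinoid domains in $X_{K'}$.

This identification preserves $K$-points. Indeed, let $M\in\cA[\lambda]$ and $j=\langle\eta,\lambda\rangle$. Then $\nabla^k(Mt^j)=M^{(k)}t^{j-k}$ with $M^{(k)}\in\cA_K[M_\kappa(1)^{-1}]$. So the image $x_1$ of $x_0$ satisfies
\[
M(x_1)=p^{-j}\sum_{k\ge0}\frac{(p-1)^k}{k!}M^{(k)}(x_0).
\]
The inverse map is given by the same formula with $p^{-1}$ in place of $p$.

Now $U(\underline\sigma,\mathbf s)$ and $U(\underline\sigma,\mathbf s')$ are the sets of $K$-points of these two fibers at which $\widetilde M_\lambda(1)$ is a unit for all $\lambda\in\sigma_l$. The congruence to the identity preserves this condition, and also $\pi(x)$ modulo $p$. The resulting bijection is analytic in both directions and Poisson, so it preserves the measure.
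\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poly}]
Let $U_{\bar b}(\underline\sigma,\mathbf s)$ be the part of $U(\underline\sigma,\mathbf s)$ over $\bar b$. By Lemmas \ref{lem:partition} and \ref{lem:flow},
\[
V(k)=V(0)+\sum_{\underline\sigma}\ \sum_{\mathbf s\in(\frac1\delta\bZ\cap(0,1])^l}\vol U_{\bar b}(\underline\sigma,\mathbf s)\cdot\big|\{\mathbf j\in\bZ_{\ge0}^l:|\mathbf s|+|\mathbf j|\le k\}\big|.
\]
Since $1\le\lceil|\mathbf s|\rceil\le l$, the last factor equals the polynomial $\binom{k+l-\lceil|\mathbf s|\rceil}{l}$ for every integer $k\ge0$.
\end{proof}

\subsection{Integration along the fibers}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
Since $q\equiv1$ modulo $e$, every $W$-torsor over $K$ splits over $K_e$. So the part of $\Omega$ over $\ft^\circ/W$, which has full measure, is covered $|W|$ times by the regular parts of the sets $\ft_{w,v}\times T^\vee_{w,v}(K)$. Here $T^\vee_{w,v}$ is the twist of $T^\vee$ by the commuting pair $(w,v)$. The measure is the product of those defined by the standard invariant forms on $\ft$ and $T^\vee$.

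Put $d=\dim\ft^w$. The eigenvalues of $w$ are closed under inversion. So by \eqref{eq:expand}, $\ft_{w,v}$ has volume $q^{-(n-d)/2}$ for this measure, and its topologically nilpotent part has volume $q^{-d-(n-d)/2}$. By the exponential map, the latter is also the volume of the maximal pro-$p$ subgroup of $T^\vee_{w,v}(K)$.

The Kottwitz homomorphism $T^\vee_{w,v}(K)\to\Lambda_{w,v}$ is surjective. Its composite with the averaging map $\Lambda_{w,v}\to\Lambda_\bQ$ is $\val$, and its kernel is the Iwahori subgroup (\cite[\S7]{Kottwitz}, \cite{HR}). The pro-$p$ subgroup has index $\det(q-v\mid\ft^w)$ in this kernel. Hence
\[
q^{2n}V(k)=\frac{q^n}{|W|}\sum_{wv=vw}\det(q-v\mid\ft^w)\int_{\ft_{w,v}(\bar b)}L_k(a)\,da,
\]
where $L_k(a)$ is the volume of $\{y:(a,y)\in\Omega(kh)\}$ when the kernel is given volume $1$.

Suppose that $k>C\dep(a)$. The zonotope of Lemma \ref{lem:deep} is stable under $\langle w,v\rangle$, so its fixed part is its image under averaging. This image is
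\[
\sum_O\ell_O\,[0,\beta_O],\qquad\ell_O=e_O\big(k+\nu_O\val_O(a)\big)\in\bZ_{>0},
\]
where $O$ runs over the orbits in $\Psi$. So $L_k(a)$ is the number of points of $\Lambda_{w,v}$ lying over a lattice zonotope. By Stanley's formula \cite[Theorem 2.2]{Stanley}, it equals
\[
\widetilde L_k(a)=\sum_{I\text{ independent}}m(I)\prod_{O\in I}\ell_O .
\]
Use this formula to define $\widetilde L_k(a)$ for all $k$. Where $k\le C\dep(a)$, both $L_k(a)$ and $\widetilde L_k(a)$ are $O((1+\dep(a))^n)$. By dominated convergence, $\int(L_k-\widetilde L_k)\,da\to0$ as $k\to\infty$.

Replacing $L_k$ by $\widetilde L_k$ in the formula for $q^{2n}V(k)$ gives a polynomial in $k$. By Proposition \ref{prop:poly}, $q^{2n}V(k)$ is also a polynomial. Their difference tends to $0$, so they are equal. Set $k=0$; the orbits outside $\Phi$ drop out.
\end{proof}

\begin{cor}\label{cor:Est}
Batyrev's stringy $\sfE$-function \cite{Batyrev} of $\cM(G,N)$ depends only on the product $q$ of its two variables. It is the rational function
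\[
\frac{q^n}{|W|}\sum_{wv=vw}\det(q-v\mid\ft^w)\sum_{I\text{ independent}}m(I)\Big(\prod_{O\in I}\nu_O\Big)\sum_{\mathbf j\in\bZ_{>0}^I}q^{-d(\mathbf j)},
\]
where $d(\mathbf j)=\sum_{r\in\bQ_{\ge0}}\rk\{\chi|_{\ft(r)}:\chi\in O\in I,\ j_O>e_Or\}$.
\end{cor}

\begin{proof}
By \eqref{eq:expand}, the set where $e_O\val_O(a)\ge j_O$ for all $O\in I$ has measure $q^{-d(\mathbf j)}$. So the displayed expression is $\sum_{\bar b}\St(\bar b)$. It is rational in $q$, because $d(\mathbf j)$ is affine linear once the ordering of the $j_O/e_O$ and the residues of the $j_O$ modulo $e$ are fixed. Sum \eqref{eq:denef} over $\bar b$ and clear denominators. This gives a linear relation among point counts of $R$-schemes, valid over every finite field over $R$. By Katz's theorem \cite{Katz}, the same relation holds for their $\sfE$-polynomials.
\end{proof}

\section{Proof of the main formula and some direct consequences}

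\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\cK=\cS_X$. We find the characters of the $C_F$ by computing the leading term of $\St(\bar b)$ in two ways. Fix a flat $F$ and $v_0\in\widetilde W_F$. For large $q$, choose $\bar a\in F^\circ(\overline\bF_q)$ with $\Fr(\bar a)=v_0\bar a$. Put $\bar b=\pr(\bar a)\in\fc(\bF_q)$.

Consider a component of $D_J^\circ$ lying over a leaf $S$. By Lemma \ref{lem:dim}(ii), its fiber over $\bar b$ has dimension at most $(n-c_S)+(2c_S-|J|)$. So its contribution to \eqref{eq:denef} is $O(q^{n+c_S-\sum_{j\in J}a(D_j)})$. By Lemma \ref{lem:stringy}(i), the exponent is less than $n$ unless $J$ is empty or consists of one relevant divisor. In these remaining cases, the components that attain the dimension bound are indexed by $\Irr(F)$. After enlarging $R$, each element of $\Irr(F)$ spreads out to a family over $F^\circ_R$ with geometrically irreducible fibers. Frobenius then permutes the components over $\bar b$ through $v_0^{\pm1}$. The Lang--Weil estimate and Corollary \ref{cor:irr} give
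\begin{equation}\label{eq:lim1}
\lim_{q\to\infty}q^{-n}\St(\bar b)=|\Irr(F)^{v_0}|=\frac1{|W_F|}\sum_{v\in v_0W_F}\ \sum_{F'\supset F}\operatorname{tr}(v\mid C_{F'}),
\end{equation}
where the trace is read as $0$ if $vF'\ne F'$.

Now use Theorem \ref{thm:volume}. By conjugating the triple $(w,v,a)$, we may integrate only over those $a$ that reduce to $\bar a$, provided we replace $1/|W|$ by $1/|W_F|$. Such $a$ exist exactly when $w\in W_F$ and $v\in v_0W_F$. They form a coset of measure $q^{-\dim\ft^w}$, which cancels the determinant in the limit.

On this coset $\val_O(a)=0$ unless $O$ vanishes on $F$. Suppose that $O$ vanishes on $F$, and let $r>0$ be minimal such that $O$ does not vanish on $\ft(r)$. The eigenvalues of $w$ on the span of $O$ are closed under Galois conjugation, so $1/r$ is their largest order, and $e_Or=k_O$. By \eqref{eq:expand}, we have $\val_O(a)\ge r$ on the coset, and for integers $i\ge0$ the part where $\val_O(a)>r+i$ has relative measure at most $q^{-i-1}$. So in the limit we may replace $e_O\val_O(a)$ by $k_O$. Put
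\[
\gamma_v(F')=\sum_{\substack{(w,I):\ wv=vw\\ F(w,I)=F'}}m(I)\prod_{O\in I}\nu_Ok_O ,
\]
which is $0$ unless $vF'=F'$. The conditions that $w\in W_F$ and that all orbits in $I$ vanish on $F$ say together that $F(w,I)\supset F$. Therefore
\begin{equation}\label{eq:lim2}
\lim_{q\to\infty}q^{-n}\St(\bar b)=\frac1{|W_F|}\sum_{v\in v_0W_F}\ \sum_{F'\supset F}\gamma_v(F').
\end{equation}

For $F'\supset F$, the set $v_0W_F\cap\widetilde W_{F'}$ is a union of cosets of $W_{F'}$. So comparing \eqref{eq:lim1} with \eqref{eq:lim2}, by induction on $\codim F$, gives
\[
\operatorname{tr}(v_0\mid C_F)=\frac1{|W_F|}\sum_{v\in v_0W_F}\gamma_v(F).
\]
Substitute this into \eqref{eq:E}. Since $\det(q-v\mid F)$ depends only on the coset $vW_F$, the result is $Z_{G,N}(q)$. The statement on resolutions follows from Lemma \ref{lem:stringy}(iii) and Poincar\'e duality.

In the good or ugly case, $\bC^\times$ contracts $X$ to a point and $\cK$ is equivariant. So $H^*(X,\cK)$ equals the stalk of $\cK$ at that point. Global cohomology satisfies the lower bound on weights and the stalk satisfies the upper bound, so $H^m_\st(X)$ is pure of weight $m$. It vanishes for odd $m$ by Theorem \ref{thm:PW}.
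\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quiver}]
Let $c_{ij}=2\delta_{ij}-\#(i\to j)-\#(j\to i)$. By a \emph{tree} $\tau$ we mean a tree on a set $\{1,\dots,k\}$, $k\geq1$, in which each vertex $a$ is labeled by a vertex $i_a$ of the quiver and two positive integers $l_a,f_a$. Put
\[
J_{ab}=-c_{i_ai_b}f_af_b\min(l_a,l_b),\qquad\wt(\tau)=\frac1{k!}\prod_a\frac{x_{i_a}^{l_af_a}}{f_a^2}\prod_{\text{edges }ab}J_{ab}.
\]
Put also $g_\tau=\gcd(f_1,\dots,f_k)$ and $r_\tau=\sum_ar_{i_a}f_a$. We first show that
\begin{equation}\label{eq:trees}
\log\sum_{\mathbf d}Z_{\mathbf d,\mathbf r}(q)x^{\mathbf d}=\sum_\tau\wt(\tau)\big(r_\tau+g_\tau(q^{g_\tau}-1)\big).
\end{equation}

A commuting pair $(w,v)$ is an action of $\bZ^2$ on the set of coordinates of $\ft$. Each of its orbits $a$ lies over a vertex $i_a$ and consists of $f_a$ cycles of $w$ of length $l_a$. There are $l$ transitive $\bZ^2$-sets of type $(l,f)$, each with $lf$ automorphisms, so $a$ is counted with weight $1/f_a$. The group $\Lambda_{w,v}$ is free, with basis $\epsilon_a$ given by the sum of the cycles in $a$.

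Write $f_O=|O|/e_O$. An orbit of weights joining $a$ to itself has $\beta_O=0$. An orbit joining $a\ne b$ has $\beta_O=\pm f_O(\epsilon_a/f_a-\epsilon_b/f_b)$ and $k_O=e_O/\max(l_a,l_b)$. The sum of $f_O\nu_Ok_O$ over these orbits is $J_{ab}$. The framing orbit at $a$ has $\beta_O=\epsilon_a$ and $f_O\nu_Ok_O=r_{i_a}f_a$.

So an independent set is a forest in which each component has at most one framing orbit, and the summand in \eqref{eq:Z} is a product over components. We compute $m(I)$ as a greatest common divisor of maximal minors. A framed component contributes $\prod f_O/\prod f_a$ to $m(I)$, and nothing to $F(w,I)$. An unframed component contributes $g_\tau\prod f_O/\prod f_a$ to $m(I)$. Its contribution to $F(w,I)$ is the space of functions on $\bZ/g_\tau$, which $v$ permutes cyclically. The exponential formula now gives \eqref{eq:trees}.

Next consider the series, over tuples $\lambda=(\lambda^i)$ of partitions,
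\[
H_{\mathbf r}(z)=\sum_\lambda\frac{z^{\sum_ir_i\ell(\lambda^i)-\frac12\sum_{i,j}c_{ij}\langle\lambda^i,\lambda^j\rangle}}{\prod_{i,l}\prod_{s=1}^{m_l(\lambda^i)}(1-z^{-s})}\,x^{|\lambda|},\qquad\langle\lambda,\mu\rangle=\sum_{s,t}\min(\lambda_s,\mu_t).
\]
Here $\ell$ is the number of parts and $m_l$ is the multiplicity of the part $l$. Hua \cite{Hua} proved that
\[
\log H_0=\sum_{\alpha}\sum_{g\geq1}\frac{A_\alpha(z^g)\,x^{g\alpha}}{g(z^g-1)} .
\]
Hausel's formula \cite{Hausel} shows that $H_{\mathbf r}/H_0$ specializes at $z=1$ to $\sum_{\mathbf d}\mathrm{eu}(\mathfrak M(\mathbf d,\mathbf r))x^{\mathbf d}$.

Expanding the denominators by Molien's formula for symmetric groups gives
\[
H_{\mathbf r}=\sum_{k\geq0}\frac1{k!}\sum_{(i_a,l_a,f_a)_{a=1}^k}\ \prod_a\frac{x_{i_a}^{l_af_a}z^{r_{i_a}f_a+J_{aa}/2}}{f_a(1-z^{-f_a})}\prod_{a<b}\big(1+(z^{J_{ab}}-1)\big).
\]
So $\log H_{\mathbf r}$ is a sum over connected graphs, and only trees have a pole at $z=1$. Therefore
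\[
\lim_{z\to1}\log(H_{\mathbf r}/H_0)=\sum_\tau r_\tau\wt(\tau),\qquad\lim_{z\to1}(z-1)\log H_0=\sum_\tau\wt(\tau).
\]
Multiplying all $f_a$ by $g$ multiplies $\wt(\tau)$ by $g^{-2}$ and replaces $x$ by $x^g$. So Hua's formula gives
\[
\sum_{g_\tau=g}\wt(\tau)=g^{-2}\sum_\alpha A_\alpha(1)x^{g\alpha}.
\]
Substituting into \eqref{eq:trees} proves the identity. The remaining statements follow by setting $q=1$, since $\mathfrak M(\mathbf d,\mathbf r)$ has no odd cohomology.
\end{proof}

\begin{example}
Let $G$ be simply connected and $N=0$. Then $X$ is the universal centralizer of an adjoint group, which is smooth with irreducible fibers. Corollary \ref{cor:irr} gives $C_F=0$ for $F\ne\ft$. So $H^*(X,\bQ)=(\bigwedge^*\ft_\bQ)^W=\bQ$ by \eqref{eq:dual}. This recovers the theorem of \cite{Jin}.
\end{example}

\begin{example}
For $G=SL_2$ and $N=(\bC^2)^{\oplus k}$, formula \eqref{eq:Z} gives $q+k$, in agreement with the resolved surface of type $D_k$.

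Let $G=G_2$, and let $N$ be the sum of $k$ copies of the $7$-dimensional representation. Put $s=k-1$. The identity contributes $q^2+(s-1)q+s^2-3s+1$ to the sum over $w$. The two classes of reflections contribute $q+3s-3$ and $q+s-3$, and the nontrivial rotations contribute $5$. So
\[
Z_{G,N}(q)=q^2+kq+k(k-1).
\]
For $k\ge4$ the Coulomb branch is conical, and its even stringy Betti numbers are $1,\ k,\ k(k-1)$.
\end{example}

\begin{example}
The closure of the minimal nilpotent orbit of $\mathfrak{so}_8$ is a Coulomb branch for $GL_2\times(\bC^\times)^3$, and it has no symplectic resolution. Here $Z_{G,N}=q^5+2q^3+q+1$. Intersection cohomology accounts for four of the five classes. The fifth comes from the blow-up of the vertex, which has log discrepancy $5$. The corresponding quiver variety is the resolved $D_4$ surface, whose cohomology also has dimension $5$.
\end{example}

\begin{example}\label{ex:impure}
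For $G=PGL_3$ and $N=\fg$ we have $X=(\ft\times T^\vee)/W$ \cite[\S6(vi)]{BFN}. It is resolved by a fiber of the summation map of the Hilbert scheme of three points on $\bC\times\bC^\times$. The relevant divisor over the leaf of codimension $2$ has $\widehat S_E=\bC\times\bC^\times$. By \eqref{eq:Hst}, the group $H^3$ of the resolution contains $\bQ(-2)$. So Theorem \ref{thm:PW} cannot be strengthened to purity, even for semisimple $G$.
\end{example}

\begin{thebibliography}{99}

\bibitem[Art]{Arthur} J. Arthur,
``The trace formula in invariant form.''
Ann. of Math. (2) 114 (1981), 1--74.

\bibitem[Bal]{Balibanu} A. Balibanu,
``The partial compactification of the universal centralizer.''
Selecta Math. (N.S.) 29 (2023), Paper No. 85.

\bibitem[Bat]{Batyrev} V. Batyrev,
``Stringy Hodge numbers of varieties with Gorenstein canonical singularities.''
Integrable systems and algebraic geometry, World Scientific, 1998, 1--32.

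\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne,
``Faisceaux pervers.''
Ast\'erisque 100 (1982).

\bibitem[Bel]{Bellamy} G. Bellamy,
``Coulomb branches have symplectic singularities.''
Lett. Math. Phys. 113 (2023).

\bibitem[BFM]{BFM} R. Bezrukavnikov, M. Finkelberg, I. Mirkovi\'c,
``Equivariant homology and $K$-theory of affine Grassmannians and Toda lattices.''
Compositio Math. 141 (2005), 746--768.

\bibitem[BiFo]{BF} R. Bielawski, L. Foscolo,
``Hypertoric varieties, $W$-Hilbert schemes, and Coulomb branches.''
arXiv:2304.08125.

\bibitem[BFN1]{BFN} A. Braverman, M. Finkelberg, H. Nakajima,
``Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II.''
Adv. Theor. Math. Phys. 22 (2018), 1071--1147.

\bibitem[BFN2]{BFN2} A. Braverman, M. Finkelberg, H. Nakajima,
``Coulomb branches of 3d $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian.''
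Adv. Theor. Math. Phys. 23 (2019), 75--166.

\bibitem[CHZ]{CHZ} S. Cremonesi, A. Hanany, A. Zaffaroni,
``Monopole operators and Hilbert series of Coulomb branches of 3d $\mathcal N=4$ gauge theories.''
JHEP 01 (2014), 005.

\bibitem[dCHM]{dCHM} M. A. de Cataldo, T. Hausel, L. Migliorini,
``Topology of Hitchin systems and Hodge theory of character varieties: the case $A_1$.''
Ann. of Math. (2) 175 (2012), 1329--1407.

\bibitem[dCKS]{dCKS} M. A. de Cataldo, Y.-J. Kim, C. Schnell,
``Meromorphic group actions and the support theorem for Lagrangian fibrations.''
arXiv:2607.12312.

\bibitem[dCM]{dCM} M. A. de Cataldo, L. Migliorini,
``The hard Lefschetz theorem and the topology of semismall maps.''
Ann. Sci. \'Ecole Norm. Sup. (4) 35 (2002), 759--772.

\bibitem[Den]{Denef} J. Denef,
``On the degree of Igusa's local zeta function.''
Amer. J. Math. 109 (1987), 991--1008.

\bibitem[GWZ]{GWZ} M. Groechenig, D. Wyss, P. Ziegler,
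``Mirror symmetry for moduli spaces of Higgs bundles via $p$-adic integration.''
Invent. Math. 221 (2020), 505--596.

\bibitem[HaRa]{HR} T. Haines, M. Rapoport,
``On parahoric subgroups.''
Adv. Math. 219 (2008), 188--198.

\bibitem[Hau]{Hausel} T. Hausel,
``Kac's conjecture from Nakajima quiver varieties.''
Invent. Math. 181 (2010), 21--37.

\bibitem[HaSt]{HS} T. Hausel, B. Sturmfels,
``Toric hyperk\"ahler varieties.''
Doc. Math. 7 (2002), 495--534.

\bibitem[Hua]{Hua} J. Hua,
``Counting representations of quivers over finite fields.''
J. Algebra 226 (2000), 1011--1033.

\bibitem[Jin]{Jin} X. Jin,
``Cohomology of the universal centralizers I: the adjoint group case.''
arXiv:2411.09041.

\bibitem[Kal]{Kaledin} D. Kaledin,
``Symplectic singularities from the Poisson point of view.''
J. Reine Angew. Math. 600 (2006), 135--156.

\bibitem[Kat]{Katz} N. Katz,
``$E$-polynomials, zeta-equivalence, and polynomial-count varieties.''
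Appendix to T. Hausel, F. Rodriguez-Villegas, Invent. Math. 174 (2008), 555--624.

\bibitem[Kol]{Kollar} J. Koll\'ar,
``Lectures on resolution of singularities.''
Ann. of Math. Studies 166, Princeton University Press, 2007.

\bibitem[Kot]{Kottwitz} R. Kottwitz,
``Isocrystals with additional structure. II.''
Compositio Math. 109 (1997), 255--339.

\bibitem[Lus]{Lusztig} G. Lusztig,
``Singularities, character formulas, and a $q$-analog of weight multiplicities.''
Ast\'erisque 101--102 (1983), 208--229.

\bibitem[MuWe]{MW} D. Muthiah, A. Weekes,
``Coulomb branches, quantized zastavas, Kac polynomials, and shuffle algebras.''
arXiv:2607.24711.

\bibitem[Nak]{Nakajima} H. Nakajima,
``Towards geometric Satake correspondence for Kac--Moody algebras: Cherkis bow varieties and affine Lie algebras of type $A$.''
arXiv:1810.04293.

\bibitem[Ngo]{Ngo} B. C. Ng\^o,
``Le lemme fondamental pour les alg\`ebres de Lie.''
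Publ. Math. Inst. Hautes \'Etudes Sci. 111 (2010), 1--169.

\bibitem[PrWe]{PW} N. Proudfoot, B. Webster,
``Intersection cohomology of hypertoric varieties.''
J. Algebraic Geom. 16 (2007), 39--63.

\bibitem[Sai]{Saito} M. Saito,
``Mixed Hodge modules.''
Publ. Res. Inst. Math. Sci. 26 (1990), 221--333.

\bibitem[Sta]{Stanley} R. Stanley,
``A zonotope associated with graphical degree sequences.''
DIMACS Ser. Discrete Math. Theoret. Comput. Sci. 4 (1991), 555--570.

\bibitem[Web]{Webster} B. Webster,
``On the geometry of Coulomb branches.''
arXiv:2607.15177.

\end{thebibliography}
\end{document}
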